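# The perimeter law for eigenvalue counts of non-Hermitian matrices with independent entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a real or complex $N\times N$ matrix with i.i.d. entries having all moments. We prove that the number of eigenvalues in a piecewise smooth bulk domain fluctuates on the scale $N^{1/4}$ and is asymptotically Gaussian, with a universal variance proportional to the perimeter. No moment matching and no density are assumed, so random sign matrices are included. This proves the optimal ("class I") hyperuniformity predicted by Cipolloni, Erdős and Kolupaiev.

## 1. Introduction

Fix a random variable $\chi$ with $\mathbb E\chi=0$, $\mathbb E|\chi|^2=1$ and all moments finite. Assume that either $\chi$ is real (the *real case*) or $\mathbb E\chi^2=0$ (the *complex case*). Put $\vartheta=\mathbb E\chi^2\in\{0,1\}$. Let $X=(x_{ab})$ have independent entries distributed as $N^{-1/2}\chi$, and let $\lambda_1,\dots,\lambda_N$ be its eigenvalues.

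Call a bounded function $f:\mathbb C\to\mathbb R$ *admissible* if it has compact support in the open unit disc and is locally constant outside a set $J$ of the following kind: $J$ is a finite union of simple regular $C^2$ arcs, which meet only at endpoints and at nonzero angles. Write $[f]$ for the jump of $f$ across $J$.

In the real case the spectrum is invariant under conjugation, so we may and do require $f(\bar z)=f(z)$. We then also require that the arcs meet $\mathbb R$ only at endpoints, and transversally. Define
$$\mathcal N(f)=\sum_j f(\lambda_j)-\frac N\pi\int f\,d^2z .$$

**Theorem 1.** *Let $f$ be admissible.*

*(a) For all $\epsilon,A>0$ and large $N$, we have $\mathbb P(|\mathcal N(f)|>N^{1/4+\epsilon})\le N^{-A}$.*

*(b) $N^{-1/4}\mathcal N(f)$ converges, in distribution and with all moments, to a centred Gaussian with variance*
$$\frac{1+\vartheta}{2\pi^{3/2}}\int_J[f]^2\,|dz| .$$

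In the complex case, a bulk domain $\Omega$ with $C^2$ boundary therefore satisfies
$$\operatorname{Var}\#\{\lambda_j\in\Omega\}\sim\frac{|\partial\Omega|}{2\pi^{3/2}}\sqrt N .$$
In the real case one applies the theorem to the average of the indicators of $\Omega$ and its mirror image. The same asymptotics holds if $\partial\Omega$ is transversal to $\mathbb R$ and to its own mirror image. The constant doubles if $\Omega$ is symmetric. The doubling is thus caused by reflection symmetry, and not by intersection with the real axis.

### Previous results

- For the complex Ginibre ensemble, the perimeter law and the central limit theorem follow from the determinantal structure; see [ChE, MMO].
- For the real Ginibre ensemble, Goel, Lopatto and Xie [GLX] treated domains away from the real axis. Byun and Lee [BL] treated centred discs and posed the problem of general domains meeting the axis.
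- Tao and Vu [TV15] proved a central limit theorem for nearly microscopic discs under four-moment matching.
- For general entries and a fixed domain, the best variance bounds are due to Cipolloni, Erdős and Kolupaiev [CEK]. They are $N^{1-1/40+\epsilon}$ in the complex case and $N^{1-1/106+\epsilon}$ in the real case. That paper predicts the order $\sqrt N$ and leaves it open.
- Lachièze-Rey [LR] obtained an almost optimal upper bound for small mesoscopic discs, after averaging over their centres.

Theorem 1 gives the order, the constant and the limit law for general entries. Its Gaussian case answers the question of [BL] for the total count in the bulk. We do not treat domains reaching the spectral edge, or real and non-real eigenvalues separately.

### Method

The count is the flux of $\log|\det(X-z)|^2$ through the boundary. This explains why the part of the real axis inside $\Omega$ does not contribute. The proof has two main ingredients.

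1. We find an exact formula for the heat semigroup applied to $\log|\det|^2$. It lets us run Stein's method directly on $X$ at every scale, and shows that the variance comes from short boundary arcs (Sections 4–5).
2. We show that local statistics are insensitive to random rank-one perturbations. We may then add a multiple of a ratio of two Ginibre matrices. This makes the characteristic polynomial a Gaussian determinant, up to explicit factors (Section 6).

Several ideas are borrowed: Girko's Hermitisation, the semigroup form of Stein's method [NP], cumulant expansions [KKP], projection onto a few rows [TV10], integration over a kernel vector [EKS, MO], and Gaussian matrix-valued analytic functions [Kr]. The double integral in Section 4 is related to the kernel in [BP].

## 2. Notation and inputs

All points $z,w$ lie in a fixed disc of radius less than $1$ centred at $0$. We write $\|\cdot\|_p$ for Schatten norms, $\|\cdot\|$ for the operator norm and $\langle\cdot\rangle$ for the normalised trace. The letter $\Xi$ denotes complex Ginibre matrices with entry variance $1/N$.

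We write $\xi\prec a$, or $\xi=O_\prec(a)$, if $\mathbb P(|\xi|>N^\epsilon a)\le N^{-A}$ for all $\epsilon,A>0$ and large $N$. Resolvent bounds hold simultaneously in their parameters, by a net argument. The variables whose expectations we estimate have polynomially bounded second moments, so $\prec$ may be used inside expectations and integrals.

Microscopic distance, arclength and gradient are
$$d(z,w)=\sqrt N|z-w|,\qquad dl=\sqrt N|dz|,\qquad \hat\nabla=N^{-1/2}\nabla_z .$$

For functions of a complex matrix, $\partial_A,\bar\partial_A$ are the Wirtinger derivatives in direction $A$, and $\partial_{ab}=\partial_{e_ae_b^*}$. Any derivative of order $j$ in $x_{ab},\bar x_{ab}$ is denoted $\nabla_{ab}^j$. Taylor expansion gives
$$\mathbb E[x_{ab}g]=\frac1N\mathbb E[(\bar\partial_{ab}+\vartheta\partial_{ab})g]+O\Big(\mathbb E\big[(|x_{ab}|^3+N^{-3/2})\sup|\nabla_{ab}^2g|\big]\Big).\tag{2.1}$$
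Here the supremum is over replacements of $x_{ab}$ by $\theta x_{ab}$, $0\le\theta\le1$.

We also use *interpolation*. Suppose that on a disc of radius $r$ we have $|g|\prec a$, where $a\ge N^{-C}$, and $|\nabla^jg|\prec N^Cr^{-j}$ for all $j\ge2$. Then $|\nabla g|\prec a/r$ at the centre. This follows from a high-order Taylor expansion on the disc of radius $rN^{-\epsilon}$.

### Hermitisation

Let $Y=X-z$, with singular values $\sigma_1(z)\le\dots\le\sigma_N(z)$. Set
$$H^z=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad G^z(\zeta)=(H^z-\zeta)^{-1},\qquad F=\begin{pmatrix}0&I\\0&0\end{pmatrix}.$$
Let $E_1,E_2$ be the projections onto the two blocks. Vectors of $\mathbb C^N$ are placed in whichever block is relevant. With $R=(Y^*Y+\eta^2)^{-1}$ and $\tilde R=(YY^*+\eta^2)^{-1}$, write
$$G_\eta=G(i\eta)=\begin{pmatrix}i\eta\tilde R&YR\\RY^*&i\eta R\end{pmatrix},\qquad L_\eta(Y)=\log\det(Y^*Y+\eta^2).$$
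The deterministic approximation of $G$ is
$$M=\begin{pmatrix}\mathsf m&-z\mathsf u\\-\bar z\mathsf u&\mathsf m\end{pmatrix},\qquad \mathsf u=\frac{\mathsf m}{\zeta+\mathsf m},\qquad -\frac1{\mathsf m}=\zeta+\mathsf m-\frac{|z|^2}{\zeta+\mathsf m}.$$
Here $\mathsf m(i\eta)=i\mu$ with $\mu\asymp1$ for $0<\eta\le1$, and $\mathsf u=1+O(|\zeta|)$.

We use the following known results for real or complex $X$. Let $x,y$ be deterministic unit vectors and let $\eta,\eta'\ge N^{-1+\epsilon}$.

**(L1)** For $\eta\le N^{100}$, we have $\langle G_\eta\rangle-i\mu\prec(N\eta)^{-1}$ and $x^*(G_\eta-M)y\prec(N\eta)^{-1/2}$.

**(L2)** For $\eta,\eta'\le1$,
$$\langle\operatorname{Im}G_\eta\,F\operatorname{Im}G_{\eta'}F^*\rangle\prec1,\qquad x^*G_\eta FG_\eta y\prec1+\frac1{\sqrt N\eta}.$$
For $|\operatorname{Re}\zeta|\le\operatorname{Im}\zeta=\eta\le N^{-1/3}$, we have $\operatorname{Tr}G(\zeta)F=-N\bar z\,\mathsf u+O_\prec(\eta^{-1/2})$. The analogous statements hold for $F^*$.

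**(L3)** For $\eta,\eta'\le1$, we have $\langle\operatorname{Im}G^z_\eta\operatorname{Im}G^w_{\eta'}\rangle\prec|z-w|^{-2}$.

**(L4)** For each $A$ there is $B$ such that $\mathbb P(\sigma_1(z)\le N^{-B})\le N^{-A}$.

(L1) is [CEHS, Theorem 2.6]. (L2) is the case $F$ of the local laws with one and two regular matrices in [CEHS, Section 4]. Indeed, on the imaginary axis $M^*M=\mathsf u$ and $M(E_1-E_2)M=-\mathsf u(E_1-E_2)$. So the regular part of $F$ at parameters $\zeta,\zeta'$ differs from $F$ by $O(|\zeta|+|\zeta'|)$ multiples of $E_1\pm E_2$, which the single-resolvent law controls. (L3) is the two-resolvent bound of [CEX]; it also follows from the singular vector overlap bound in [CEK]. (L4) is from [TV08].

### Consequences

Put $D_\eta^z=((H^z)^2+\eta^2)^{-1/4}$ and $D=D_{1/N}$. These matrices are block diagonal and decreasing in $\eta$. In the real case $(D^z)^T=D^{\bar z}$.

We have $\|H\|\le C$ with overwhelming probability, and then $D_\eta^2\le C\sum_{j\ge0,\,2^j\eta\le1}\operatorname{Im}G_{2^j\eta}$. Hence, for $1/N\le\eta\le1$,
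$$\|Dx\|\prec1,\quad\|D_\eta^2\|_2\prec\sqrt{N/\eta},\quad\|DFD\|_2\prec\sqrt N,\quad\|D^zD^w\|_2\prec\frac N{1+d(z,w)}.\tag{2.2}$$
For $\eta'\ge\eta$ we can write $G(\pm i\eta')=D_\eta BD_\eta$ with $\|B\|\le1$. A trace of two or more such resolvents, separated by matrices $A_i$, is therefore at most $\prod\|D_\eta A_iD_\eta\|_2$. We use this bound throughout.

Integrating (L1) in $\eta$ and using (L4) gives, for each $z$, the standard estimate
$$L_\eta(X-z)-N(|z|^2-1)\prec1+N\eta\qquad(0\le\eta\le1).\tag{2.3}$$
It may be integrated in $z$ even for $\eta=0$, since logarithms are locally square integrable.

Let $\Lambda_s(z)=1+(s+N\sigma_1(z))^{-1}$. Then $D_\eta^2\le C\Lambda_sD^2$ for $\eta\ge s/N$. First-order perturbation theory and (2.2) give
$$|\hat\nabla(N\sigma_1)|\prec1+N\sigma_1.\tag{2.4}$$
Put $\Phi_0(z)=L_0(X-z)-N(|z|^2-1)$. For $1/N\le s\le1$, wherever $N\sigma_1\ge s$, we have
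$$|\hat\nabla^j\Phi_0|\prec s^{-j}.\tag{2.5}$$
This follows from (2.3) at $\eta=1/N$ for $j=0$, from the trace bound for $j\ge2$, and by interpolation for $j=1$.

An *arc* means a subarc of $J$ or a line segment, possibly translated or dilated by a factor $1+o(1)$. We put $\ell=\max(1,\sqrt N|\Gamma|)$ and divide $\Gamma$ into $O(\ell)$ *cells* of length at most $N^{-1/2}$. In the real case, an arc is *off-axis* if it lies in $\{\operatorname{Im}z\ge N^{-3/10}\}$. In the complex case every arc is called off-axis.

**Lemma 2.** *Let $\Gamma$ be off-axis and $N^{-1/3}\le s\le1$. Let $\mathcal B_s$ be the number of cells containing a point with $N\sigma_1\le s$. Then, for $z\in\Gamma$,*
$$\mathbb E\Lambda_s(z)^2\prec1,\qquad\int_\Gamma\Lambda_s^2\,dl\prec\ell+s^{-2},\qquad\mathbb E\mathcal B_s\prec\ell s,\qquad\mathcal B_s\prec\ell s+1 .$$

*Proof.* Take $z_1,\dots,z_p\in\Gamma$ with mutual microscopic distances at least $N^\epsilon$, where $\epsilon<1/5$, and take $s_i\in[N^{-1/3},1]$. We claim that
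$$\mathbb P\big(N\sigma_1(z_i)\le s_i\text{ for all }i\big)\prec\prod s_i^2.\tag{2.6}$$

Fix a set $T$ of $p$ rows. Choose an $N\times p$ isometry $V_i$, depending only on the other rows, whose range is annihilated by those rows of $X-z_i$. Let $v$ be a column of $V_i$. Put $z=z_i$, $y=Yv$ and $\eta=N^{-1+\delta}$.

The vector $y$ is supported on $T$, and $v=RY^*y+\eta^2Rv$. By (L1),
$$v_T=-\bar zy+o(\|y\|)+O(\sqrt\eta).$$
Independence gives $(Xv)_T\prec N^{-1/2}$. Since $y=(Xv)_T-zv_T$ and $|z|<1$, we get $\|y\|\prec\sqrt\eta$. Also $\|D^{-1}v\|\le\|Dy\|+\sqrt\eta$. As $\delta$ is arbitrary, $\|D^{-1}v\|\prec N^{-1/2}$. By (2.2), the entries of $V_i$ are $O_\prec(N^{-1/2})$. Likewise $V_i^*V_j$ for $i\ne j$, and $\vartheta V_i^TV_j$ for all $i,j$, are $O_\prec(N^{-\epsilon})$.

Condition on the other rows. The $p\times p$ matrices $B_i=\sqrt N((X-z_i)V_i)_T$ form a real random vector with covariance $\frac12I+o(1)$. This vector is a constant plus a sum of independent terms with coefficients $O_\prec(N^{-1/2})$. Its characteristic function is therefore at most $e^{-c|\theta|^2}$ for $|\theta|\le N^{2/5}$. By Esseen's inequality, every ball of radius $N^{-2/5}$ has probability at most $C$ times its volume.

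Moreover $\|B_i\|\prec1$. The complex $p\times p$ matrices with norm at most $N^\delta$ and least singular value at most $3s$ have volume at most $N^{C\delta}s^2$. Hence
$$\mathbb P(\sigma_{\min}(B_i)\le2s_i\text{ for all }i)\prec\prod s_i^2 .$$

On the event in (2.6), the lowest left singular vector $u$ at $z_i$ satisfies $\|u\|_\infty\prec N^{-1/2}$. So, for any $\delta>0$, at least $N^{1-\delta}$ of its coordinates exceed $\frac12N^{-1/2}$ in modulus. If $T$ contains one of them, then $\sigma_{\min}(B_i)\le2s_i$, because $u_T^*B_i=\sqrt N\,u^*YV_i$. Averaging over $T$ proves (2.6).

A dyadic decomposition now gives $\mathbb E\prod\Lambda_s(z_i)^2\prec1$. By (2.4) and nets of microscopic spacing $s$, any $q$ separated cells are all counted by $\mathcal B_s$ with probability $\prec s^q$. In each $p$-tuple of points or cells, select a maximal $N^\epsilon$-separated subset. This gives
$$\mathbb E\Big(\int_\Gamma\Lambda_s^2dl\Big)^p\prec\sum_{q\le p}\ell^q(N^\epsilon s^{-2})^{p-q},\qquad\mathbb E\mathcal B_s^p\prec\sum_{q\le p}(\ell s)^qN^{\epsilon(p-q)}.$$
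Markov's inequality finishes the proof. ∎

## 3. A Schatten norm estimate

**Lemma 3.** *Let $1\le m=N\eta\le CN^{3/5}$. In the real case assume $|\operatorname{Im}z|\ge cm^{-1/6}$. Then $\|D_\eta FD_\eta\|_4\prec\sqrt N\,m^{-1/36}$.*

*Proof.* By the dyadic bound on $D_\eta^2$, it suffices to show $T\prec m^{-1/9}$, where
$$T=N^{-2}\operatorname{Tr}(\mathcal CF_4),\qquad\mathcal C=G_1F_1G_2F_2G_3F_3G_4 .$$
Here $F_j\in\{F,F^*\}$, and $G_j=G(\zeta_j)$ with $\zeta_j=\pm i\eta_j$ and $\eta\le\eta_j\le1$.

By cyclicity and symmetry, assume that $\eta_4$ is minimal and $F_4=F^*$. If $\eta_4>N^{-2/5}$, then $T\prec(N\eta_4^2)^{-1}\le N^{-1/5}$. Otherwise replace $\eta$ by $\eta_4$. Since $T\prec1$, we may assume $m\ge N^\epsilon$.

The identity $HG_1=1+\zeta_1G_1$ gives
$$\sum_{a,b}x_{ab}\,\mathcal C_{N+b,N+a}=z\operatorname{Tr}\mathcal CE_2+\zeta_1N^2T+\operatorname{Tr}(F^*F_1G_2F_2G_3F_3G_4).\tag{3.1}$$
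By (2.2), an insertion $F$ or $F^*$ between two resolvents costs $\sqrt N$, and any bounded insertion costs $N/\sqrt m$. So the last term is $O_\prec(N^2m^{-1/2})$.

Multiply (3.1) by $N^{-2}\phi$, where $\phi=T^{p-1}\bar T^p$, and apply (2.1). The derivative $\bar\partial_{ab}$ falling on $G_j$ produces
$$-N^{-3}\operatorname{Tr}(G_1F_1\cdots G_jE_2)\operatorname{Tr}(G_jF_j\cdots G_4F^*).$$

- For $j=1$ this is $-\mathsf m(\zeta_1)T+O_\prec(m^{-1})$.
- For $j=2,3$ it is $O_\prec(m^{-1/2})$.
- For $j=4$, (L2) shows that it equals $N^{-2}z\operatorname{Tr}\mathcal CE_2+O_\prec(\sqrt\eta+m^{-1})$. It cancels the first term on the right of (3.1). Note that $\sqrt\eta\le m^{-1/3}$.

When $\bar\partial_{ab}$ falls on $T$ or $\bar T$, the sum over $a,b$ is $N^{-5}$ times a trace with eight insertions of $F$ or $F^*$ and one of $E_2$. This is $O_\prec(m^{-1/2})$.

In the real case, each $\partial_{ab}$ term is a single trace with two junctions between a resolvent and a transposed resolvent. One junction carries $E_2$ and costs $N/d(z,\bar z)$. The other costs $N/\sqrt m$. These terms are $\prec\sqrt N/(d(z,\bar z)\sqrt m)\prec m^{-1/3}$.

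Finally, consider the remainder in (2.1). Up to powers of $T$ and $\bar T$, each term of $N^{-2}\nabla_{ab}^2(\mathcal C_{N+b,N+a}\phi)$ is $N^{-1/2}$ times three entries of matrices $D_\eta BD_\eta$ with $\|B\|\prec1$. Three of the six indices lie in $\{a,N+a\}$ and three in $\{b,N+b\}$. So one entry has an index of each kind. Its root mean square over $a,b$ is $\prec N^{-1}\|D_\eta^2\|_2\prec m^{-1/2}$. Scaling $x_{ab}$ changes these entries and $T$ by $O_\prec(N^{-1/2})$.

Since $|\zeta_1+\mathsf m(\zeta_1)|\ge c$, we conclude that
$$\mathbb E|T|^{2p}\prec m^{-1/3}\sum_{j=1}^3\mathbb E(|T|+N^{-1/2})^{2p-j}.$$
Young's and Markov's inequalities give $T\prec m^{-1/9}$. ∎

## 4. The heat flow of the log-determinant

In this section $Y$ is any complex matrix. Put $U_t(Y)=\mathbb E L_0(Y+\sqrt t\,\Xi)$ and $b_j=N\sigma_j^2/t$.

**Lemma 4.** *If $\xi_1,\dots,\xi_N$ are independent standard exponential variables, then*
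$$U_t(Y)=\mathbb E\max_{\tau\ge0}\Big[\sum_j\xi_j\log(\sigma_j^2+t\tau/N)-\tau\Big].$$

*Proof.* By continuity we may assume that $Y$ is invertible. Both sides then tend to $L_0(Y)$ as $t\downarrow0$.

Let $\Sigma(\tau)=\sum\xi_j/(b_j+\tau)$. The maximiser $\tau(\xi)$ solves $\Sigma(\tau)=1$ if $\Sigma(0)>1$, and is zero otherwise. Taking $t\tau/N$ as the variable, the envelope theorem shows that the right side has $t$-derivative $\mathbb E\tau(\xi)/t$.

Let $B=\sqrt{N/t}\,Y$ and $Z=B+\sqrt N\,\Xi$. By the heat equation, $t\partial_tU_t$ is the expectation of $\sum\partial_{ab}\bar\partial_{ab}\log|\det Z|^2$. By the Poincaré–Lelong formula, this distribution is $\pi$ times the surface measure of $\{\det Z=0\}$.

Fibre this hypersurface over the kernel $[v]\in\mathbb{CP}^{N-1}$. Moving $v$ by $\varepsilon\perp v$ displaces $Z$ normally to the fibre by $-Z\varepsilon v^*$. The Jacobian is therefore $\det(Z_\perp^*Z_\perp)$, where $Z_\perp$ is the restriction of $Z$ to $v^\perp$. With $p_j=|v_j|^2$ in the singular basis of $B$, we obtain
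$$t\partial_tU_t=\int_{p_j\ge0,\ \sum p_j=1}e^{-\sum b_jp_j}\,\mathbb E\det(Z_\perp^*Z_\perp)\,dp_1\cdots dp_{N-1}.$$
The Cauchy–Binet formula gives
$$\mathbb E\det(Z_\perp^*Z_\perp)=\int_0^\infty\tau e^{-\tau}\det(B_\perp^*B_\perp+\tau)\,d\tau .$$
The last determinant equals $\prod_j(b_j+\tau)\sum_ip_i/(b_i+\tau)$. This is exactly the Jacobian of the substitution $\xi_j=(b_j+\tau)p_j$, which maps onto $\{\Sigma(0)>1\}$. Hence $t\partial_tU_t=\mathbb E\tau(\xi)$. ∎

Let $\tau_*\in[1,N]$ be the least $\tau\ge1$ with $\sum(b_j+\tau)^{-1}\le1$. Set
$$r_j=(b_j+\tau_*)^{-1},\qquad\nu^2=\sum r_j^2,\qquad\eta_*=\sqrt{t\tau_*/N},\qquad D_*=D_{\eta_*}.$$
Write $G^{(x)}=G(i\eta_*\sqrt{1+x/\tau_*})$. For $\mathbf A=\begin{pmatrix}0&A\\A'&0\end{pmatrix}$ define
$$\|\mathbf A\|_*=\|D_*\mathbf AD_*\|_2,\qquad\|\mathbf A\|_\#=\|\mathbf A\|_*+\sup_{|x|\le\tau_*/2}|\operatorname{Tr}(G^{(x)}-G^{(0)})\mathbf A| .$$

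**Lemma 5.** *There are an absolute constant $c_0>0$ and a holomorphic function $\mathcal R=O(\log N)$ on $\{\|\mathbf A\|_*<c_0\}$ such that, when $A'=A^*$,*
$$U_t(Y+A)=L_{\eta_*}(Y+A)-\tau_*+\mathcal R(\mathbf A).$$
*Suppose also that $\tau_*\ge N^\epsilon$ and $\nu^2\ge c/\tau_*$. Then $\mathcal R(\mathbf A)-\mathcal R(0)=O(1/\tau_*)$ on $\{\|\mathbf A\|_\#<c_0\}$, and $\|\mathbf A\|_\#\le C\sqrt{\tau_*}\|\mathbf A\|_*$ for all $\mathbf A$.*

*Proof.* **The representation.** Let
$$P_{\mathbf A}(\tau)=\det((Y^*+A')(Y+A)+t\tau/N),\qquad p_{\mathbf A}(x)=e^{-x}\frac{P_{\mathbf A}(\tau_*+x)}{P_{\mathbf A}(\tau_*)},$$
and $p=p_0$. The maximum in Lemma 4 exceeds the value at $\tau_*$ by
$$\int_0^{\tau_*}(1-\Sigma)_+d\tau+\int_{\tau_*}^\infty(\Sigma-1)_+d\tau .$$
The integral $\frac1{2\pi i}\int_{a+i\mathbb R}e^{\theta u}\theta^{-2}d\theta$ equals $u_+$ for $a>0$ and $(-u)_+$ for $a<0$. Apply these facts to $Y+A$ and take the expectation over $\xi$. This gives the stated identity with
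$$\mathcal R(\mathbf A)=\int_{-\tau_*}^\infty\frac{dx}{2\pi i}\int_{i\mathbb R}\frac{p_{\mathbf A}(x)}{p_{\mathbf A}(y)}\frac{dy}{(y-x)^2}.\tag{4.1}$$

**The range $\operatorname{Re}x\ge-\tau_*/2$.** Here $\|D_*^{-1}G^{(x)}D_*^{-1}\|\le C$. Therefore
$$\log\frac{P_{\mathbf A}}{P_0}(\tau_*+x)=\log\det(1+G^{(x)}\mathbf A)=\operatorname{Tr}G^{(x)}\mathbf A+O(\|\mathbf A\|_*^2).$$
In the singular bases, $\operatorname{Tr}G^{(x)}\mathbf A=\sum k_j/(1+xr_j)$ with $\sum|k_j|^2\le2\|\mathbf A\|_*^2$. Thus $\omega=\log(p_{\mathbf A}/p)$ satisfies
$$|\omega(x)|\le C\|\mathbf A\|_*(1+Q(x)^{1/2}),\qquad Q(x)=\sum_j\Big|\frac{xr_j}{1+xr_j}\Big|^2.\tag{4.2}$$
The same computation gives the comparison of norms, since $\nu^2\le1/\tau_*$.

Either $\sum r_j=1$ or $\tau_*=1$. Hence $\log p(x)\le1-cQ(x)$ for real $x\ge-\tau_*/2$. For imaginary $y$ we have $\log|p(y)|\ge Q(y)/2$. For such $x,y$, (4.2) gives
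$$|p_{\mathbf A}(x)|\le Cp(x)^{1/2},\qquad|p_{\mathbf A}(y)|\ge c|p(y)|^{1/2}\ge c.\tag{4.3}$$

**The range $-\tau_*\le x\le-\tau_*/2$.** In the singular basis, $p_{\mathbf A}(x)=e^{-x}\det(1+x\operatorname{diag}(r_j)+xK)$ for a matrix $K$ independent of $x$. The resolvent expansion gives $\tau_*\|K\|_2\le Cc_0$. By (4.2) and Cauchy's estimate,
$$\tau_*|\operatorname{Tr}K|=\tau_*|\omega'(0)|\le C(1+\tau_*\nu).$$
For $0\le\delta\le1$ and real $|e|\le\varepsilon\le1/100$, we have
$$\tfrac12\log(\delta^2+2\delta e+\varepsilon^2)\le\delta-1+e-\tfrac14(1-\delta)^2+C\varepsilon^2 .$$
This is immediate for $\delta\le1/100$. Otherwise it follows from concavity of the logarithm and $\log\delta\le\delta-1-(1-\delta)^2/2$. Apply it to the column norms, with $\delta=1+xr_j$, $e=x\operatorname{Re}K_{jj}$ and $\varepsilon=\|xKe_j\|$. Hadamard's inequality yields
$$|p_{\mathbf A}(x)|\le Ce^{-c\tau_*^2\nu^2}.\tag{4.4}$$

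**Convergence.** For $|x|\ge1/4$, the inner integral in (4.1) is $O(|p_{\mathbf A}(x)|/|x|)$. Since $p(x)\le(1+x)^Ne^{-x}$ for $x\ge0$, this range contributes $O(\log N)$.

For $|x|<1/4$, subtract $1$ from the ratio in (4.1), which does not change the inner integral. The numerator is then $O(\min(1,|x-y|))$, so this range contributes $O(1)$. The convergence is uniform, and $\mathcal R$ is holomorphic.

**The refined bound.** Now $\nu^2\asymp1/\tau_*$. By (4.3), (4.4) and concavity of $\log p$, we may restrict $\mathcal R(\mathbf A)-\mathcal R(0)$ to $|x|,|y|\le\sqrt{\tau_*}\log N$, with negligible error. Its integrand is
$$\frac{p(x)}{p(y)}\cdot\frac{e^{\omega(x)-\omega(y)}-1}{(x-y)^2}.$$
We have $|\omega|\le C$ on $|x|\le\tau_*/2$. Also $|x|+|y|\le2|x-y|$, because $x$ is real and $y$ is imaginary. Hence
$$e^{\omega(x)-\omega(y)}-1=\omega'(0)(x-y)+O(|x-y|^2\tau_*^{-2}),\qquad\omega'(0)=O(\tau_*^{-1}),$$
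$$p(x)/p(y)=e^{-\nu^2(x^2+|y|^2)/2}\big(1+O(|x-y|^3\tau_*^{-2})\big).$$
The leading term is odd under $(x,y)\mapsto(-x,-y)$ and integrates to zero. The other terms integrate to $O(1/\tau_*)$. ∎

## 5. Fluctuations at each scale

Define
$$\Phi_t(z)=\mathbb E_\Xi L_0\big(e^{-t/2}X+\sqrt{1-e^{-t}}\,\Xi-z\big)-N(|z|^2-1),$$
$$Z_t=Z_t(\Gamma)=\frac1{4\pi}\int_\Gamma\partial_n\Phi_t\,|dz| .$$
With $t'=e^t-1$, the expectation equals $U_{t'}(X-e^{t/2}z)-Nt$. We apply Section 4 to this matrix at time $t'$. The quantities $D_*$ and $\Lambda_s$ are evaluated at $e^{t/2}z$, and we suppress the dilation in the notation.

The equation defining $\tau_*$ reads $t'\operatorname{Im}\langle G_{\eta_*}\rangle=\eta_*$ unless $\tau_*=1$. Put $m=Nt$. Always $\eta_*\ge\sqrt m/N$. By (L1), $\eta_*\prec1/N$ if $m\le1$. If $N^\epsilon\le m\le N^{3/5}$, then with overwhelming probability
$$\eta_*\asymp t,\qquad\tau_*\asymp m,\qquad\nu^2\asymp1/m.\tag{5.1}$$

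**Lemma 6.** *For $0\le t\le1/N$, the positive measure $\Delta\Phi_t+4N$ gives mass $O_\prec(1)$ to microscopic unit discs, and $Z_t(\Gamma)\prec\ell$ for every arc. If $t=s^2/N$ with $N^{-3/10}\le s\le N^{-\epsilon}$, then*
$$Z_0-Z_t\prec\mathcal B_{N^\epsilon s}+\ell N^{-1/2}.$$

*Proof.* Lemmas 4 and 5 give $L_0\le U_{t'}\le L_{\eta_*}+C\log N$. By (2.3), the average of $|\Phi_t|$ over a disc of bounded microscopic radius is $O_\prec(1)$. Testing against a cutoff gives the mass bound.

The Riesz decomposition now writes $\Phi_t$ locally as a logarithmic potential of total variation $O_\prec(1)$, plus a harmonic function of size $O_\prec(1)$. The flux of $\log|z-w|$ through a cell is bounded uniformly in $w$. So each cell contributes $O_\prec(1)$.

Consider a cell not counted by $\mathcal B_{N^\epsilon s}$. By (2.2) and (2.4), $\sum1/b_j\prec N^{-2\epsilon}$ on its microscopic $s$-neighbourhood. We have
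$$U_{t'}-L_0=\int_0^\infty\mathbb E(\Sigma-1)_+d\tau,\qquad\mathbb E\Sigma^p\le p!\Big(\sum_j(b_j+\tau)^{-1}\Big)^p .$$
So $U_{t'}-L_0$ is smaller than any power of $N$ there. By interpolation, so is its gradient. The dilation moves the cell by $O(s^2N^{-1/2})$ microscopic units. By (2.5), this changes its flux by $O_\prec(N^{-1/2})$. ∎

### Derivatives in the matrix entries

Let $N^{-3/5}\le m\le N^{3/5}$, $s=\min(1,\sqrt m)$ and $\Lambda=\Lambda_s$. By Lemma 5 and Cauchy's estimates, a derivative of $U_{t'}$ of order at least two is at most $C\log N$ times the product of the $*$-norms of its directions.

The directions corresponding to $\hat\nabla$ and $\nabla_{ab}$ have $*$-norm $O_\prec(\Lambda)$, by (2.2). Thus
$$|\hat\nabla^i\nabla_{ab}^j\Phi_t|\prec\Lambda^{i+j}\qquad(i+j\ge2).\tag{5.2}$$
This persists when $x_{ab}$ is scaled, since $\Lambda N^{-1/2}\le2N^{-1/5}$.

Let $\mathcal G_t(z)$ be the matrix with $(b,a)$ entry $N^{-3/2}\partial_{ab}\partial_n\Phi_t(z)$, placed in the lower left block. By duality, $\mathcal G_t=N^{-1}D_*BD_*$ with $\|B\|_2\prec\Lambda$. Consequently
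$$|\operatorname{Tr}\mathcal G_t(z)\mathcal G_t(w)^*|\prec N^{-2}\Lambda(z)\Lambda(w)\|D_*^zD_*^w\|^2\prec\frac{\Lambda(z)^2\Lambda(w)^2}{(1+d(z,w))^2}.\tag{5.3}$$
The same bound holds for two different times below $N^{-1/2}$, each with its own $\Lambda$. In the real case it also holds with the transpose in place of the adjoint, and $d(z,\bar w)$ in place of $d(z,w)$.

Define
$$\mathsf g^2=N^{-2}\sum_{a,b}|\partial_{ab}Z_t|^2,\qquad\mathsf b_j=\max_{a,b}\sup|\nabla_{ab}^jZ_t|,\qquad\mathsf q=\vartheta N^{-2}\Big|\sum_{a,b}\partial_{ab}^2Z_t\Big| .$$
We say that *condition $(\mathrm F_m)$* holds in the complex case, and also in the real case when $\operatorname{Im}z\ge m^{-1/6}$ on $\Gamma$.

**Lemma 7.** *Let $\Gamma$ be off-axis.*

*(a) If $m\le1$ and $I=\ell+s^{-2}$, then $\mathsf b_j\prec s^{1-j}I$ and $\mathsf g^2\prec s^{-3/2}I+s^{-2}$.*

*(b) If $m\ge1$, then $\mathsf b_j\prec\ell m^{-5/6}$ and $\mathsf g^2\prec\ell/m$. Under $(\mathrm F_m)$ we have $\mathsf g^2\prec\ell m^{-19/18}$. If $m\ge N^\epsilon$, then $|\hat\nabla\Phi_t|\prec m^{-1/2}$.*

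*(c) In the real case, $\mathsf q\prec\int_\Gamma\Lambda^3d(z,\bar z)^{-2}\,dl$.*

*Proof.* (a) The bound on $\mathsf b_j$ follows from (5.2) and Lemma 2.

For $\mathsf g$, use $\partial_ng\,|dz|=2i\,\bar\partial_zg\,d\bar z-i\,dg$ with $g=\partial_A\Phi_t$. The endpoint terms contribute $O_\prec(1/s)$ to $\mathsf g$. Indeed, the matrix gradient of $\Phi_t$ has Hilbert–Schmidt norm $O_\prec(N\Lambda)$, by Lemma 5 and (2.2).

Put $\mathsf n=N^{-1}\partial_z\bar\partial_zU_{t'}\ge0$. Since $U_{t'}$ is plurisubharmonic, the Cauchy–Schwarz inequality for its complex Hessian gives
$$N^{-1/2}|\bar\partial_z\partial_AU_{t'}|\prec\mathsf n^{1/2}\Lambda\|D\mathbf AD\|_2 .$$
The argument for (5.3) therefore bounds the remaining contribution to $\mathsf g^2$ by
$$\sum_{\rm cells}\Big(\int\mathsf n^{1/2}\Lambda\,dl\Big)^2\le\max_{\rm cells}\int\mathsf n\,dl\cdot\int_\Gamma\Lambda^2dl .$$
Average $\mathsf n$ over discs of microscopic radius $\delta$. Lemma 6 and (5.2) give $\int_{\rm cell}\mathsf n\,dl\prec\delta^{-1}+\delta s^{-3}$. Take $\delta=s^{3/2}$ and use Lemma 2.

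(b) We have $\|D_*^zD_*^w\|\prec N/(m+d(z,w))$, so (5.3) gives $\mathsf g^2\prec\ell/m$. For the other claims we may assume $m\ge N^\epsilon$, and use (5.1).

A coordinate direction has $\#$-norm $O_\prec(1)$. By (L2),
$$\|N^{-1/2}F\|_\#\prec1+m/\sqrt N\le2m^{1/6}.$$
Lemma 5 then gives
$$\hat\nabla\nabla_{ab}^j\mathcal R\prec m^{-5/6}\quad(j\ge0),\qquad\hat\nabla\partial_A\mathcal R\prec m^{-1/3}\|\mathbf A\|_*.\tag{5.4}$$
For $j\ge1$, each term of $\hat\nabla\nabla_{ab}^jL_{\eta_*}$ is a product of entries of $G$ and one entry of $N^{-1/2}GFG$ or $N^{-1/2}GF^*G$. By (L2) it is $\prec N^{-1/2}+m^{-1}\le2m^{-5/6}$. Scaling $x_{ab}$ adds $O_\prec(N^{-1/2})$, by (5.2). This bounds $\mathsf b_j$.

By (5.4), $\mathcal R$ contributes $O_\prec(\ell m^{-5/3})$ to $\mathsf g^2$. Under $(\mathrm F_m)$, Lemma 3 shows that the $L_{\eta_*}$ part of $\mathcal G_t$ is $N^{-1}D_*BD_*$ with $\|B\|_4\prec m^{-1/36}$. Put $O=D_*^zD_*^w$. By Hölder's inequality, the inner products of this part are
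$$\prec N^{-2}m^{-1/18}\|O\|\,\|O\|_2\prec\frac{m^{-19/18}}{1+d(z,w)}.$$
Integration over $\Gamma\times\Gamma$ gives the improved bound.

Finally, (L1) and the equation for $\eta_*$ give $\mathsf u(i\eta_*)=e^{-t}+O_\prec(1/N)$. Also $\partial_zL_\eta(X-z)=-\operatorname{Tr}G_\eta F$. So (L2) and (5.4) give $|\hat\nabla\Phi_t|\prec m^{-1/2}$.

(c) Write $Y=\sum\sigma_ju_jv_j^*$ and $A_{ij}=u_i^*Av_j$. Since $U_{t'}$ depends only on singular values, its holomorphic Hessian at $Y$ is invariant under $A_{ij}\mapsto e^{i(\theta_i-\theta_j)}A_{ij}$. So it contains only the monomials $A_{ii}A_{jj}$ and $A_{ij}A_{ji}$. By Lemma 5, their coefficients are
$$\prec(\sigma_i^2+\eta_*^2)^{-1/2}(\sigma_j^2+\eta_*^2)^{-1/2}.$$
Summed over $A=e_ae_b^*$, either monomial gives $\overline{u_i^Tu_j}\,v_i^Tv_j$. Hence
$$N^{-2}\Big|\sum_{a,b}\partial_{ab}^2U_{t'}\Big|\prec N^{-2}\|D_*D_*^T\|_2^2\prec\Lambda^2d(z,\bar z)^{-2}.$$
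Interpolation, with (5.2) and (2.4), bounds $\hat\nabla$ of this quantity by $\Lambda^3d(z,\bar z)^{-2}$. ∎

### Stein's identity

We have $\partial_tZ_t=\mathcal LZ_t$, where, on real-valued functions,
$$\mathcal LW=\frac1N\sum\partial_{ab}\bar\partial_{ab}W-\operatorname{Re}\sum x_{ab}\partial_{ab}W .$$
Put $\mathcal Q(W,\phi)=N^{-1}\operatorname{Re}\sum\partial_{ab}W\,(\bar\partial_{ab}+\vartheta\partial_{ab})\phi$. For real $W,\phi$, formula (2.1) gives
$$-\mathbb E[\phi\mathcal LW]=\mathbb E\mathcal Q(W,\phi)+\frac\vartheta N\operatorname{Re}\mathbb E\Big[\phi\sum\partial_{ab}^2W\Big]+O_\prec\Big(N^{-3/2}\sum\mathbb E\sup|\nabla_{ab}^2(\phi\,\partial_{ab}W)|\Big),\tag{5.5}$$
up to an error smaller than every power of $N$.

**Proposition 8.** *Let $\Gamma\subset J$ be an off-axis arc and $t=m/N$.*

*(a) If $N^{-3/5}\le m\le1$, then $Z_0-Z_t\prec m^{1/8}\sqrt\ell+N^{9/40}$.*

*(b) If $1\le m\le N^{3/5}$, then $Z_t\prec\sqrt\ell$. Under $(\mathrm F_m)$ we have $Z_t\prec m^{-1/36}\sqrt\ell$.*

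*Proof.* Take a time interval $[t,t_+]$ with $t_+\le2t$. Put $Z=Z_t-Z_{t_+}$ and $W=\int_t^{t_+}Z_r\,dr$, so that $Z=-\mathcal LW$. Let $\mathsf g,\mathsf b_j,\mathsf q$ now denote deterministic $\prec$-bounds valid on this interval. Set
$$\hat Z=|Z|+N^{-1/2}\mathsf b_1,\qquad\hat{\mathsf g}=\mathsf g+N^{-1/2}\mathsf b_2 .$$
Apply (5.5) with $\phi=Z^{2p-1}$, and use Cauchy–Schwarz in $a,b$. This gives
$$\mathbb EZ^{2p}\prec m\,\mathbb E\big[(\mathsf q+N^{-1/2}\mathsf b_3)\hat Z^{2p-1}+\hat{\mathsf g}^2\hat Z^{2p-2}+N^{-1/2}\mathsf b_1\hat{\mathsf g}^2\hat Z^{2p-3}\big].$$
Hence
$$Z\prec\sqrt m\,\mathsf g+m\mathsf q+N^{-1/2}(\mathsf b_1+\sqrt m\,\mathsf b_2+m\mathsf b_3).\tag{5.6}$$

(a) By Lemmas 2 and 7, $\mathsf q\prec s^{-1}IN^{-2/5}$, and (5.6) becomes
$$Z\prec s^{1/4}\sqrt\ell+s^{-3/4}+N^{1/10}.$$
Sum dyadically down to $s=N^{-3/10}$. At that time, Lemmas 2 and 6 give $Z_0-Z_t\prec N^{1/5}$.

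(b) In the real case, first remove the part of $\Gamma$ where $d(z,\bar z)\le m^{3/4}$. This part is empty unless $m\ge N^{1/5}$. By transversality, its microscopic length is $O(\min(\ell,m^{3/4}))$. By the gradient bound in Lemma 7(b), it contributes $O_\prec(\sqrt\ell\,m^{-1/8})$ to $Z$. On the rest of $\Gamma$,
$$m\mathsf q\prec m\min(\ell m^{-3/2},m^{-3/4})\le\sqrt\ell\,m^{-1/8}.$$

The $\mathsf b_j$ terms in (5.6) are $\prec\ell N^{-2/5}\prec\sqrt\ell N^{-3/20}$. The term $\sqrt m\,\mathsf g$ is $\prec\sqrt\ell$, and $\prec\sqrt\ell\,m^{-1/36}$ under $(\mathrm F_m)$.

Sum dyadically up to $m=N^{3/5}$. At that time, the gradient bound gives $Z_t\prec\ell N^{-3/10}\prec\sqrt\ell N^{-1/20}$. ∎

**Proof of Theorem 1(a).** By Green's formula, $\mathcal N(f)$ is the sum of $[f]Z_0(\Gamma)$ over the arcs of $J$, up to $O(\#\{\lambda_j\in J\})$.

In the real case, conjugate arcs contribute equally. The portions within $N^{-3/10}$ of $\mathbb R$ contribute $O_\prec(N^{1/5})$, by Lemma 6. Lemmas 2 and 6 also give $\#\{\lambda_j\in J\}\prec N^{1/5}$. Proposition 8 with $m=1$ bounds the remaining fluxes by $O_\prec(N^{1/4})$. ∎

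## 6. Quantitative local universality

**Lemma 9.** *Let $\Xi,\Xi'$ be jointly circular Gaussian Ginibre matrices. Assume that the pairs of corresponding entries are independent, with correlation $e^{-a_j/2}$ in column $j$. Define*
$$\mathcal D(a)=\tfrac12\mathbb E(L_0(\Xi)-L_0(\Xi'))^2,\qquad\psi_N(x)=\mathcal D(x/N,\dots,x/N).$$
*If $\beta=(\sum a_j^2)^{1/2}+|\sum a_j-x|\le1$, then $|\mathcal D(a)-\psi_N(x)|\le C\sqrt\beta$.*

*Proof.* By phase invariance, the Wiener chaos expansion of $L_0$ has components only in bidegrees $(n,n)$. View the $n$-th component as an operator $f_n$ on $\operatorname{Sym}^n(\mathbb C^N\otimes\mathbb C^N)$. It commutes with $U(N)$ acting on the column indices, and hence with $GL(N)$.

Put $w_n=\|f_n\|_2^2$ and $\omega_n=\operatorname{Tr}(f_n^*f_n\,\cdot)/w_n$. Mehler's formula gives
$$\mathcal D(a)=\sum_{n\ge1}w_n\,\omega_n(1-e^{-\mathsf A}),$$
where $\mathsf A$ is the sum of $\operatorname{diag}(a_j)$ acting on each of the $n$ column indices.

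By invariance, the one-index marginal of the state $\omega_n$ is $I/N$. Its two-index marginal is a mixture of the normalised symmetric and antisymmetric projections. For traceless Hermitian $b$, these give $b\otimes b$ the expectations $\pm\operatorname{Tr}b^2/(N(N\pm1))$. With $y=n/N$, it follows that
$$\omega_n(\mathsf A)=y\sum a_j,\qquad\operatorname{Var}_{\omega_n}\mathsf A\le(y+y^2)\sum a_j^2.\tag{6.1}$$
Since $\mathsf A\ge0$, Taylor's formula gives $|\omega_n(e^{-\mathsf A})-e^{-yx}|\le C\min(1,y\beta)$. It remains to show that
$$\sum_nw_n\min(1,y\beta)\le C\sqrt\beta .$$

Take $a=(\beta,0,\dots,0)$. Expansion along the first column gives $\mathcal D(a)=\frac12\mathbb E(\log|g/g'|^2)^2\le C\sqrt\beta$, where $g,g'$ are scalar complex Gaussians with correlation $e^{-\beta/2}$.

For a lower bound, decrease $\beta$ to $\min(\beta,(1+2y)^{-1})$ in the $n$-th term, and use (6.1) with $1-e^{-u}\ge u-u^2/2$. This gives $\omega_n(1-e^{-\mathsf A})\ge\frac16\min(1,y\beta)$, as required. ∎

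From now on fix
$$m_1=N^\kappa,\qquad\ell=m_1^2,\qquad h=\ell^{-20},\qquad k=h^{-C_0},\qquad\eta_0=\frac1{Nk}.$$
The absolute constant $C_0$ is chosen large, and then the absolute constant $\kappa>0$ is chosen small. Exponents denoted $C$ below do not depend on these choices.

A *window* is a disc of microscopic radius $2\ell$. In the real case it must lie in $\{\operatorname{Im}z\ge m_1^{-1/6}/2\}$. A *test density* is a real function $\rho$ supported in a window, with $\int\rho=0$ and $|\rho|\le Nh^{-3}$. Thus $\|\rho\|_{L^1}\le h^{-4}$. Define
$$\mathcal S_\eta(\rho;X)=\int\rho(z)\big[L_\eta(X-z)-N|z|^2\big]d^2z,$$
$$\mathsf V(\rho)=-\iint\rho(z)\rho(w)\psi_N(d(z,w)^2)\,d^2z\,d^2w .$$

**Proposition 10.** *Let $\mathcal H=1$, or let $\mathcal H=\mathcal S_0(\rho')^2$ where the windows of $\rho$ and $\rho'$ are at distance at least $N^{-1/4}$. Then*
$$\mathbb E\big[(\mathcal S_0(\rho)^2-\mathsf V(\rho))\mathcal H\big]=O(h^{10}).$$

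*Proof.* **Step 1: regularisation.** Choose a smooth $\Theta$ with $0\le\Theta(x)\le x^2$, equal to $x^2$ for $|x|\le h^{-5}$. We require that $\Theta$ and its derivatives are $O(h^{-10})$. Put $\mathcal F(X)=\Theta(\mathcal S_{\eta_0}(\rho;X))$.

By (2.3), $\mathcal S_0\prec h^{-4}$ and $L_{\eta_0}-L_0\prec1$. Also
$$0\le L_{\eta_0}(Y)-L_0(Y)\le2\eta_0\|Y^{-1}\|_1,\tag{6.2}$$
and the right side is $\prec\Lambda_0/k$. By (2.6), $\mathbb E|\mathcal S_{\eta_0}-\mathcal S_0|\prec h^{-4}k^{-1/2}$. We may therefore replace $\mathcal S_0(\rho)^2$ by $\mathcal F$, and regularise $\mathcal H$ in the same way. The error is $O_\prec(h^{-C}k^{-1/2})$.

**Step 2: bounds for perturbed matrices.** Let $u_j,v_j$ be independent complex Gaussian vectors with covariance $I/N$. Let $c_j\ge0$ satisfy $\sum c_j\le k^2$, and put
$$\tilde X=X+\sum_{j=1}^Nc_ju_jv_j^* .$$
Let $\tilde G^z$ be its Hermitised resolvent at $i\eta_0$. With $\eta_1=k^5/N$, we claim that
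$$\tilde G^z=G^z_{\eta_1}+D^zBD^z,\qquad\|B\|_2\prec k^C.\tag{6.3}$$

Write the Hermitised perturbation as $\mathcal W\mathsf P\mathcal W^*$. The columns of $\mathcal W$ are $\sqrt{c_j}(u_j,0)$ and $\sqrt{c_j}(0,v_j)$, and $\mathsf P$ swaps each pair. Let $\mathsf C$ be the diagonal matrix of the corresponding $c_j$. By (L1),
$$\|\mathcal W^*G_{\eta_1}\mathcal W-i\mu\mathsf C\|_2\prec k^{-1/2}.$$
Since $\mathsf P$ and $\mathsf C$ commute, $\|(\mathsf P+i\mu\mathsf C)^{-1}\|\le1$. Also $\|D\mathcal W\|_2^2\prec k^2$. Woodbury's formula now gives (6.3) for the perturbed resolvent $G'$ at $i\eta_1$. To reach $\eta_0$, use
$$\tilde G=G'+i(\eta_0-\eta_1)G'^2-(\eta_0-\eta_1)^2G'\tilde GG',$$
together with $\|D^2\|_2\prec N$ and $\|\tilde G\|\le Nk$.

Let $x,y$ be coordinate vectors, or any of $u_j,v_j,\bar v_j$. From (6.3), (2.2) and (L2),
$$x^*\tilde Gy\prec k^C,\qquad N^{-1}\operatorname{Tr}\tilde G^z_{21}=-\bar z+O_\prec(k^CN^{-1/2}).\tag{6.4}$$
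The identity
$$(w-z)\tilde G^zF\tilde G^w=E_2\tilde G^w-\tilde G^zE_1-i\eta_0\tilde G^z(E_1-E_2)\tilde G^w$$
and the relation $\eta_0\tilde G\tilde G^*=\operatorname{Im}\tilde G$ also give
$$x^*\tilde G^z_{21}\tilde G^w_{21}y\prec k^C|z-w|^{-1}.\tag{6.5}$$

**Step 3: invariance under rank-one perturbations.** We prove that
$$\mathbb E[\mathcal F(\tilde X)\mathcal H(X)]\approx\mathbb E[\mathcal F(X)\mathcal H(X)],\tag{6.6}$$
where $\approx$ means equality up to $O_\prec(k^CN^{-1/4})$.

Fix $j$ and abbreviate $c=c_j$, $u=u_j$, $v=v_j$. Below, $\mathcal F$ is evaluated at $\tilde X$ and $\mathcal H$ at $X$. Note that $\partial_A\mathcal F=\Theta'\int\rho\operatorname{Tr}(\tilde G_{21}A)$. Set
$$\mathcal J=\frac1N\sum_a\mathbb E[\mathcal H\,\bar\partial_{e_av^*}\partial_{e_av^*}\mathcal F].$$
Gaussian integration by parts in $u$ gives
$$\mathbb E[\mathcal H\,\partial_{uv^*}\mathcal F]=c\mathcal J,\qquad\partial_c\mathbb E[\mathcal F\mathcal H]=2c\mathcal J.\tag{6.7}$$
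We compute the following quantity in two ways:
$$\mathcal I=\mathbb E[\mathcal H\,\partial_{Xvv^*}\mathcal F]=\sum_{a,b}\mathbb E[x_{ab}v_b\,\mathcal H\,\partial_{e_av^*}\mathcal F].$$

*First computation.* Apply (2.1). The terms in which $\bar\partial_{ab}$ falls on $\partial_{e_av^*}\mathcal F$ sum to $\mathcal J$.

When it falls on $\mathcal H$, we obtain integrals of $N^{-1}v^*\tilde G^z_{21}(G^w_{\eta_0})_{12}v$, with $z,w$ in different windows. These are $\prec k^C/d(z,w)$, by (6.3) and (2.2). The $\vartheta\partial_{ab}$ terms have the same form with a transposed resolvent, and are $\prec k^C/d(z,\bar w)$. Both distances are at least $N^{1/4}$.

For the remainder in (2.1), apply that formula after averaging over $v$. We have $\mathbb E_v[v_bg]=N^{-1}\mathbb E_v\partial_{\bar v_b}g$. By (6.4), the second derivatives of this function in $x_{ab}$ are $O_\prec(k^C/N)$. The total remainder is thus $O_\prec(k^CN^{-1/2})$. Hence $\mathcal I\approx\mathcal J$.

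*Second computation.* In $\partial_{Xvv^*}\mathcal F=\Theta'\int\rho\,v^*\tilde G_{21}Xv$, substitute
$$Xv=(\tilde X-z)v+zv-c\|v\|^2u-\sum_{i\ne j}c_i(v_i^*v)u_i .$$
The last sum is negligible, and $\|v\|^2=1+O_\prec(N^{-1/2})$. The first term gives $\|v\|^2+i\eta_0v^*\tilde G_{22}v$, which contributes negligibly because $\int\rho=0$. By (6.7),
$$\mathcal I\approx\int\rho(z)\,z\,\mathbb E[\mathcal H\Theta'\,v^*\tilde G^z_{21}v]\,d^2z-c^2\mathcal J .$$
Integrate by parts in the rightmost $v$. The expectation becomes
$$\mathbb E\Big[\mathcal H\Theta'\,(1-c\,v^*\tilde G^z_{21}u)\frac{\operatorname{Tr}\tilde G^z_{21}}N\Big]+\frac cN\mathbb E\Big[\mathcal H\Theta''\int\rho(w)\,v^*\tilde G^z_{21}\tilde G^w_{21}u\,d^2w\Big].$$
The second term is negligible by (6.5). In the first, use (6.4), $\int\rho=0$ and (6.7). If $z_0$ is the centre of the window, we obtain
$$\mathcal I\approx(|z_0|^2-1)c^2\mathcal J .$$

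Comparing the two computations gives $(1+(1-|z_0|^2)c^2)\mathcal J\approx0$. Since $|z_0|<1$, we have $\mathcal J\approx0$. Integrating (6.7) successively in each $c_j$, and using $\sum c_j^2\le k^4$, proves (6.6).

**Step 4: adding a ratio of Ginibre matrices.** Let $S=\Xi_1^{-1}\Xi_2$ be independent of $X$, and let $\eta=k/N$. The law of $S$ is bi-unitarily invariant, and so equals that of its transpose. Therefore $\eta S$ has the law of $\sum c_ju_j\tilde v_j^*$. Here $c_j=\eta/\sigma_j(\Xi_1)$ are independent of the vectors, and $(\tilde v_j)$ is the Gram–Schmidt orthonormalisation of $(v_j)$.

We have $\mathbb P(N\sigma_1(\Xi_1)\le s)\le s^2$ [Ed]. Together with (2.2), this gives $\mathbb E\|\Xi_1^{-1}\|_1\prec N$. Hence $\sum c_j\le k^2$ outside an event of probability $O_\prec(1/k)$, and then $c_j\le k^2/j$.

The vector $\tilde v_j-v_j$ has a unitarily invariant law and norm $O_\prec(\sqrt{j/N})$. So $\|D(\tilde v_j-v_j)\|\prec\sqrt{j/N}$. Let $\mathbf A$ be the Hermitisation of $\sum c_ju_j(\tilde v_j-v_j)^*$. Gaussian moment bounds in the $u_j$ give
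$$\|D\mathbf AD\|_2^2+|\operatorname{Tr}G_{\eta_1}\mathbf A|^2\prec\sum c_j^2\,j/N\prec k^4/N .$$
By (6.3), replacing $v_j$ by $\tilde v_j$ changes $L_{\eta_0}$ by $\log\det(1+\tilde G\mathbf A)\prec k^CN^{-1/2}$. Thus (6.6) yields
$$\mathbb E[\mathcal F(X)\mathcal H(X)]=\mathbb E[\mathcal F(X+\eta S)\mathcal H(X)]+O_\prec(h^{-C}k^{-1}+k^CN^{-1/4}).\tag{6.8}$$

**Step 5: the conditional law given $X$.** With $R,\tilde R$ taken at $\eta=k/N$, the matrices
$$\mathcal V_z=\binom{YR^{1/2}}{\eta R^{1/2}},\qquad\mathcal V_z'=\binom{\eta\tilde R^{1/2}}{-Y^*\tilde R^{1/2}}$$
are isometries with orthogonal ranges. So $\Xi_z=(\Xi_1\ \Xi_2)\mathcal V_z$ and $\Xi_z'=(\Xi_1\ \Xi_2)\mathcal V_z'$ are independent Ginibre matrices. Since $Y+\eta S=\Xi_1^{-1}\Xi_zR^{-1/2}$, we have
$$L_0(Y+\eta S)=L_0(\Xi_z)+L_\eta(Y)-L_0(\Xi_1),\tag{6.9}$$
$$(Y+\eta S)^{-1}=RY^*+\eta R^{1/2}\Xi_z^{-1}\Xi_z'\tilde R^{1/2}.$$
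The second identity and unitary invariance give
$$\mathbb E_S\|(Y+\eta S)^{-1}\|_1\le\operatorname{Tr}R^{1/2}+\eta\langle R\rangle\,\mathbb E\|S\|_1\prec N .$$
By (6.2), we may replace $\eta_0$ by $0$ in $\mathcal F(X+\eta S)$, at expected cost $O_\prec(h^{-C}/k)$.

By (L2), $|\hat\nabla(L_\eta-N|z|^2)|\prec k^{-1/2}$. So (6.9) and $\int\rho=0$ give
$$\mathcal S_0(\rho;X+\eta S)=\int\rho(z)L_0(\Xi_z)\,d^2z+O_\prec(h^{-5}k^{-1/2}).$$
The variable $L_0(\Xi)$ is a sum of independent log-gamma variables, and its centred $L^p$ norms are $O_p(\sqrt{\log N})$. Thus the truncation $\Theta$ can also be removed.

After right unitary rotations, $\Xi_z$ and $\Xi_w$ satisfy the hypotheses of Lemma 9. The parameters are $a_j=-\log\cos^2\theta_j$, where $\theta_j$ are the principal angles between the ranges of $\mathcal V_z$ and $\mathcal V_w$. Therefore
$$\mathbb E_S\Big(\int\rho\,L_0(\Xi_z)\Big)^2=-\iint\rho(z)\rho(w)\,\mathcal D(a(z,w))\,d^2z\,d^2w .$$

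To estimate the angles, note that
$$\mathcal V_z\mathcal V_z^*-E_1=(iE_1+E_2)\,\gamma(z)\,(E_1-iE_2),\qquad\gamma(z)=\eta G^z_\eta .$$
So $\gamma(z)-\gamma(w)$ has singular values $\sin\theta_j$, each twice. Differentiate $\gamma$ along a line with respect to microscopic arclength. Lemma 3 gives
$$\|\gamma'\|_4\prec k^{-1/36},\qquad\|\gamma''\|_2\prec k^{-1/18}.$$
Moreover,
$$\|\gamma'\|_2^2=\frac{2\eta^2}N\operatorname{Tr}R\tilde R=\frac2N\partial_z\bar\partial_zL_\eta=2+O_\prec(k^{-1/2}).$$
The last equality follows by interpolation from the gradient bound above. Within a window we conclude that
$$\Big(\sum a_j^2\Big)^{1/2}+\Big|\sum a_j-d(z,w)^2\Big|\prec\ell^3k^{-1/18}.$$

Lemma 9 now gives $\mathbb E_S\mathcal F(X+\eta S)=\mathsf V(\rho)+O_\prec(h^{-C}k^{-1/36})$. Insert this in (6.8). The total error is $O_\prec(h^{-C}k^{-1/36}+k^CN^{-1/4})$, which is $O(h^{10})$ for our choice of $C_0$ and $\kappa$. ∎

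## 7. Proof of Theorem 1(b)

**Reduction to short arcs.** In the real case, keep only the part of $J$ in $\{\operatorname{Im}z\ge m_1^{-1/6}\}$. By Lemma 6 and Proposition 8, the discarded part of the upper half of $J$ contributes $O_\prec(N^{1/4}m_1^{-1/12})$.

Cut the remaining curves into $n=O(\sqrt N/\ell)$ arcs $\Gamma_i$ of microscopic length $\ell$, discarding $O(1)$ shorter pieces. Give $\Gamma_i$ the weight $\alpha_i=(1+\vartheta)[f]$. Then
$$N^{-1/2}\ell\sum\alpha_i^2\longrightarrow(1+\vartheta)\int_J[f]^2|dz|.\tag{7.1}$$

Let $t_1=h^2/N$ and $t_2=m_1/N$. Define
$$T_i=\alpha_i(Z_{t_1}-Z_{t_2})(\Gamma_i),\qquad W_i=\alpha_i\int_{t_1}^{t_2}Z_t(\Gamma_i)\,dt,$$
and put $T=N^{-1/4}\sum T_i$ and $W=N^{-1/4}\sum W_i$. Then $T_i=-\mathcal LW_i$. The $\Gamma_i$ join to form $O(1)$ long arcs, so Proposition 8 gives
$$N^{-1/4}\mathcal N(f)-T\prec N^{-c},\qquad T\prec1 .$$
It suffices to find the limiting moments of $T$.

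**An approximate Gaussian identity.** On $[t_1,t_2]$ we have $\Lambda\le2/h$. By (5.2), (5.3), Lemma 6 and Proposition 8, the following hold for $1\le j\le3$:

- $T_i$, $\nabla^j_{ab}T_i$ and $N\nabla^j_{ab}W_i$ are $\prec h^{-C}$.
- $\nabla^j_{ab}T$ and $N\nabla^j_{ab}W$ are $\prec h^{-C}N^{1/4}$.
- The root mean squares over $a,b$ of $\nabla_{ab}T$ and $N\nabla_{ab}W$ are $\prec h^{-C}$.
- $\mathcal Q(W_i,T)\prec h^{-C}N^{-1/4}$.

Let $\phi$ be a real polynomial. Apply (5.5) to the pairs $(W,\phi(T))$ and $(W_i,T_i\phi'(T))$. In each remainder term, at most one derivative of $T$ or $W$ needs the supremum bound; the others use the root mean square bound. The $\vartheta$ term is controlled by Lemma 7(c). We obtain
$$\mathbb E[T\phi(T)]=\mathbb E[\mathcal Q(W,T)\phi'(T)]+O_\prec(h^{-C}N^{-1/4}),$$
$$\mathbb E[T_i^2\phi'(T)]=\mathbb E[\mathcal Q(W_i,T_i)\phi'(T)]+O_\prec(h^{-C}N^{-1/4}).$$

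For the terms $\mathcal Q(W_i,T_j)$ with $i\ne j$, use (5.3). The factor belonging to $W_i$ satisfies $N\int_{t_1}^{t_2}\Lambda^2dt\le Cm_1$ deterministically. The factor belonging to $T_j$ satisfies $\mathbb E\Lambda^2\prec1$, by Lemma 2. In the real case $d(z,\bar w)\ge d(z,w)$. Since arcs meet at nonzero angles,
$$\sum_{i\ne j}\mathbb E|\mathcal Q(W_i,T_j)|\prec m_1\sum_{i\ne j}\int_{\Gamma_i}\int_{\Gamma_j}\frac{dl\,dl}{(1+d(z,w))^2}\prec m_1n\prec\frac{\sqrt N}{m_1}.$$
Consequently
$$\mathbb E[T\phi(T)]=\mathbb E\Big[\phi'(T)\,N^{-1/2}\sum T_i^2\Big]+O(N^{-c}).\tag{7.2}$$
Taking $\phi(x)=x$ shows that $N^{-1/2}\sum\mathbb ET_i^2\prec1$.

**A law of large numbers.** Let $\Gamma_i'$ be the segment of the same length as $\Gamma_i$, tangent to it at its midpoint. Average $Z_0(\Gamma_i'+w)$ over $w$, using a fixed smooth radial probability density scaled to microscopic radius $h$. Integration by parts shows that this average equals $\mathcal S_0(\rho_i)$ for a test density $\rho_i$.

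The $\rho_i$ differ only by rigid motions. So $V_N=\mathsf V(\rho_i)/\ell$ depends only on $N$, and not on $i$, $f$ or $\chi$.

Let $\mathcal B=\mathcal B_{h^{1/4}}$ for the arc $\Gamma_i$. Lemma 2 gives $\mathbb E\mathcal B^2\prec\ell^2h^{1/4}\le1$. Lemma 6 and (2.5) give
$$Z_{t_1}(\Gamma_i)-\mathcal S_0(\rho_i)\prec\mathcal B+\ell h^{1/2}.$$
Together with Proposition 8(b), this yields
$$\|T_i-\alpha_i\mathcal S_0(\rho_i)\|_{L^2}\prec\sqrt\ell\,m_1^{-1/36}.$$
By Cauchy–Schwarz, we may therefore replace $T_i^2$ by $\alpha_i^2\mathcal S_0(\rho_i)^2$ in (7.2).

If the windows of $\rho_i$ and $\rho_j$ are at distance at least $N^{-1/4}$, Proposition 10 gives
$$\mathbb E[(\mathcal S_0(\rho_i)^2-\ell V_N)(\mathcal S_0(\rho_j)^2-\ell V_N)]=O(1).$$
There are $O(nN^{1/4})$ other pairs, and each contributes $O_\prec(h^{-16})$. Hence
$$\Big\|N^{-1/2}\sum\alpha_i^2(\mathcal S_0(\rho_i)^2-\ell V_N)\Big\|_{L^2}\prec\ell^{-1}.$$
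Put $s_N^2=V_NN^{-1/2}\ell\sum\alpha_i^2$. Then (7.2) gives $\mathbb ET=o(1)$ and
$$\mathbb ET^{p+1}=p\,s_N^2\,\mathbb ET^{p-1}+o(1)\qquad(p\ge1).\tag{7.3}$$

**The constant.** Apply (7.1) and (7.3) to the complex Ginibre ensemble and the centred disc of radius $r<1$. By Kostlan's theorem [Ko], the count is a sum of independent Bernoulli variables with parameters $\mathbb P(\mathrm{Gamma}(j)\le Nr^2)$, $1\le j\le N$. Its variance is asymptotic to $r\sqrt{N/\pi}$. Thus $2\pi rV_N\to r/\sqrt\pi$, that is,
$$V_N\to\frac1{2\pi^{3/2}}.$$

Since $V_N$ does not depend on $\chi$ or $f$, (7.1) shows that $s_N^2$ always converges to the variance in Theorem 1. By (7.3), all moments of $T$ converge to the corresponding Gaussian moments. This proves Theorem 1(b). ∎
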